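\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[A reverse Faber--Krahn inequality at fixed perimeter]{A reverse Faber--Krahn inequality at fixed perimeter for the Robin problem with negative parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

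\begin{document}

\begin{abstract}
We prove that, among all bounded Lipschitz open subsets of $\R^n$ with given perimeter, the ball uniquely maximizes the first Robin eigenvalue with any negative boundary parameter. This settles a conjecture of Antunes, Freitas and Krej\v{c}i\v{r}\'ik. The inequality comes with a stability estimate, and it holds for the $p$-Laplacian and on manifolds with nonnegative Ricci curvature and Euclidean volume growth. The proof is a reduction to one dimension, through a mean value lemma on the contact set of the logarithm of the eigenfunction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the shape which maximizes the first Robin eigenvalue when the boundary parameter is negative and the perimeter is prescribed. We first describe the question for a bounded Lipschitz open set $\Omega\subset\R^n$, $n\ge2$, with outer unit normal $\nu$. Given $\beta>0$, the Robin problem with parameter $-\beta$ is
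\begin{equation*}
\begin{cases}
-\Delta v=\lambda v&\text{in }\Omega,\\
\partial_\nu v-\beta v=0&\text{on }\partial\Omega.
\end{cases}
\end{equation*}
Its lowest eigenvalue is the case $p=2$ of
\begin{equation}\label{eq:lambda}
\lambda_\beta(\Omega):=\min_{0\ne u\in W^{1,p}(\Omega)}\frac{\int_\Omega|\nabla u|^p-\beta\int_{\partial\Omega}|u|^p}{\int_\Omega|u|^p},\qquad 1<p<\infty.
\end{equation}
Testing with a constant shows that $\lambda_\beta(\Omega)<0$.

In 1977, Bareket \cite{Bar} conjectured that the disc maximizes the eigenvalue among planar domains of given area. Freitas and Krej\v{c}i\v{r}\'ik \cite{FK} disproved this, and its analogue in every dimension: for large $\beta$, a spherical shell does better than the ball of equal volume. Antunes, Freitas and Krej\v{c}i\v{r}\'ik \cite{AFK} then showed that the disc is the maximizer among $C^2$ planar domains of given \emph{perimeter}. They conjectured that in every dimension, for $p=2$,
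\begin{equation}\label{eq:conj}
\lambda_\beta(\Omega)\le\lambda_\beta(B)\qquad\text{if $B$ is a ball with }\Per(B)=\Per(\Omega).
\end{equation}
Bucur, Ferone, Nitsch and Trombetti \cite{BFNT} proved \eqref{eq:conj} for convex sets, and Vikulova \cite{Vik} for convex or axiconvex sets in $\R^3$. Within the convex class, stability estimates and the case $p\neq2$ were obtained in \cite{CL,AGM}. Results on surfaces can be found in \cite{KL}. These works use test functions which depend on the distance from the boundary. They need an upper bound for the area of the inner parallel surfaces, which fails for general sets when $n\ge3$. To our knowledge, \eqref{eq:conj} has remained open in every dimension $n\ge 3$.

\subsubsection*{Nonnegative Ricci curvature}
Our argument uses only the Ricci curvature and the volume growth of the ambient space. Let $(M,g)$ be a complete, connected, noncompact Riemannian manifold of dimension $n\ge2$, without boundary, such that
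\begin{equation}\label{eq:M}
\Ric\ge0,\qquad \theta:=\lim_{r\to\infty}\frac{|\{\sfd(o,\cdot)<r\}|}{\omega_nr^n}>0 .
\end{equation}
Here $o\in M$, $|\cdot|$ denotes volume and $\omega_n$ is the volume of the Euclidean unit ball. For $M=\R^n$ we have $\theta=1$. The symbol $B_r$ always denotes a \emph{Euclidean} ball of radius $r$. To a nonempty bounded Lipschitz open set $\Omega\subset M$ we associate a radius $R$ and a deficit $D(\Omega)$ by
\begin{equation}\label{eq:R}
\Per(\Omega)=\theta\Per(B_R),\qquad D(\Omega):=1-\frac{|\Omega|}{\theta|B_R|}.
\end{equation}
Brendle's isoperimetric inequality \cite{Bre} says that $D(\Omega)\ge0$.

\subsubsection*{Main result}
We prove the following statement.

\begin{theorem}[Reverse Faber--Krahn inequality]\label{thm:main}
Let $(M,g)$ satisfy \eqref{eq:M}, let $p\in(1,\infty)$ and $\beta>0$. Let $\Omega\subset M$ be a nonempty bounded Lipschitz open set, and define $R$ by \eqref{eq:R}. Then
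\begin{equation}\label{eq:main}
\lambda_\beta(\Omega)\le\big(1+c\,D(\Omega)\big)\lambda_\beta(B_R)\le\lambda_\beta(B_R),
\end{equation}
where $c>0$ depends only on $n$, $p$ and $\beta R^{p-1}$. Moreover, $\lambda_\beta(\Omega)=\lambda_\beta(B_R)$ if and only if $M$ is isometric to $\R^n$ and $\Omega$ is a ball. In particular, \eqref{eq:conj} holds in every dimension.
\end{theorem}

There is no assumption on the topology of $\Omega$ or on the curvature of $\partial\Omega$. The constant $c$ is given in \eqref{eq:c}.

The inequality connects two geometric statements. As $\beta\to0$, it reduces to the isoperimetric inequality. As $\beta\to\infty$, for smooth $\Omega\subset\R^n$ and $p=2$, one has $\lambda_\beta(\Omega)=-\beta^2-\beta H_{\max}+o(\beta)$, where $H_{\max}$ is the maximum of the sum of the principal curvatures \cite{PP}. In this limit \eqref{eq:conj} gives Almgren's inequality $H_{\max}\ge(n-1)/R$ \cite{Alm}.

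\subsubsection*{Strategy of the proof}
Our proof resembles the scheme used by Caputo and Rossi \cite{CR} for the heat content, which goes back to Savo \cite{Sav}. There, one integrates over the superlevel sets of the distance $\delta$ from $\partial\Omega$ and pushes the distributional Laplacian of $\delta$ forward to the half-line. A mean value lemma then produces a one-dimensional equation whose boundary datum is $\Per(\Omega)$, and this equation is solved by Duhamel's principle. The simplest instance of the lemma, for smooth $\Omega$ and small $r$, is
\begin{equation}\label{eq:CR}
\Per(\{\delta>r\})=\Per(\Omega)+\int_{\{0<\delta<r\}}\Delta\delta .
\end{equation}

For a general set, $\Delta\delta$ has no sign. Our argument differs in two respects. Let $v$ be the first eigenfunction and $\phi:=\log v$. First, we let $\varrho(x)$ be the radius at which the radial solution of the same equation has logarithmic derivative $|\nabla\phi(x)|$. We slice by $\varrho$ in place of $\delta$; on a ball, the two functions have the same level sets. Second, we integrate only over the set $\Gamma$ where $\phi$ is touched from below by an affine function, or by its Riemannian substitute. The envelope of these supporting functions shows that the rest of $\Omega$ contributes with a favorable sign, and an analogue of \eqref{eq:CR} holds as an inequality (Proposition \ref{prop:mean}). On the other hand, the rays issuing from $\Gamma$ reach all of $M$ at infinity, so every slice of $\Gamma$ is large (Proposition \ref{prop:transport}). Together, these facts give a linear differential inequality of first order, to which we apply Duhamel's principle.

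Several ingredients come from other work. Contact sets were used to prove the isoperimetric inequality by Cabr\'e \cite{Cab}, and Section \ref{sec:contact} adapts Brendle's Riemannian version \cite{Bre} of that argument. Convex envelopes were combined with Cabr\'e's method in \cite{CGPRS}. The splitting of the Jacobian in Lemma \ref{lem:jac} is standard in optimal transport, see \cite[Ch.\ 14]{Vil}. The quotient $|\nabla v|/v$ is also central in the Bossel--Daners proof of the Faber--Krahn inequality for positive parameter \cite{Dan}.

\subsubsection*{Final comments}
Bareket's original conjecture, with a volume constraint, is still expected to hold for simply connected planar domains \cite{AFK}. We do not address it. Theorem \ref{thm:main} also suggests an analogue on $\mathsf{RCD}(0,N)$ spaces, but our proof uses the smooth structure.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects background material and describes the radial solution. In Section \ref{sec:contact} we define the contact set and bound its slices from below. Section \ref{sec:mean} contains the mean value lemma. We prove Theorem \ref{thm:main} in Section \ref{sec:proof}, using an approximation result from Appendix \ref{app}.

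\section{Preliminaries}\label{sec:prelim}

From now on $(M,g)$ satisfies \eqref{eq:M} and $p\in(1,\infty)$ is fixed. We set $p':=p/(p-1)$ and $\sigma:=\theta n\omega_n$. Integrals over subsets of $M$ are taken with respect to $\vol$, and integrals over boundaries with respect to $\mathcal H^{n-1}$. An open set is \emph{Lipschitz} if, near each boundary point and in suitable smooth coordinates, it is the subgraph of a Lipschitz function. In that case $\Per(\Omega)=\mathcal H^{n-1}(\partial\Omega)$.

\subsection{The first eigenfunction}
On a bounded Lipschitz open set, the trace $W^{1,p}(\Omega)\to L^p(\partial\Omega)$ is compact, and for every $\epsilon>0$
\begin{equation}\label{eq:trace}
\int_{\partial\Omega}|u|^p\le\epsilon\int_\Omega|\nabla u|^p+C_\epsilon\int_\Omega|u|^p .
\end{equation}
Hence \eqref{eq:lambda} has a minimizer $v\ge0$.

Suppose that $\Omega$ is connected and has smooth boundary. We use the following standard facts, which for $p=2$ belong to classical linear theory. The function $v$ is bounded by Moser iteration, and it belongs to $C^1(\overline\Omega)$ by \cite{Lie}. It is positive on $\overline\Omega$ by the strong maximum principle and the boundary point lemma \cite{PS}. It is smooth on $\Omega\cap\{\nabla v\ne0\}$ by Schauder theory. For $\phi:=\log v\in C^1(\overline\Omega)$, the Euler--Lagrange equations read
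\begin{equation}\label{eq:phi}
\begin{cases}
\Div(|\nabla\phi|^{p-2}\nabla\phi)=-\lambda_\beta(\Omega)-(p-1)|\nabla\phi|^p&\text{in }\Omega,\\
|\nabla\phi|^{p-2}\partial_\nu\phi=\beta&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Replacing $(g,\beta)$ with $(k^2g,k^{1-p}\beta)$ multiplies the eigenvalue by $k^{-p}$ and preserves \eqref{eq:M}, with the same $\theta$.

\subsection{Semiconvex functions}
A function is \emph{locally semiconvex} if, in local coordinates, it is the sum of a convex function and a smooth one. By Alexandrov's theorem, it has a second-order Taylor expansion at almost every point. We use this expansion to define its gradient and Hessian. If $K\subset M$ is compact, the functions $-\sfd^2(\cdot,y)$, $y\in K$, are locally semiconvex with constants independent of $y$; see \cite[Ch.\ 10 and 14]{Vil}.

At a point where $\psi$ has a second-order expansion and $\nabla\psi\ne0$, we write
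\[
N_\psi:=\frac{\nabla\psi}{|\nabla\psi|},\qquad q_\psi:=\Hess\psi(N_\psi,N_\psi),\qquad h_\psi:=\Delta\psi-q_\psi .
\]
Thus $h_\psi$ is the trace of $\Hess\psi$ on $N_\psi^\perp$. If $\psi$ is smooth, then
\begin{equation}\label{eq:qh}
\la\nabla|\nabla\psi|,N_\psi\ra=q_\psi,\qquad \Div N_\psi=\frac{h_\psi}{|\nabla\psi|}.
\end{equation}
Given $0\le\zeta\in C_c((0,\infty))$, let $m(t):=\int_0^t\zeta$ and
\[
\mathcal L_\zeta\psi:=\zeta(|\nabla\psi|)\,q_\psi+\frac{m(|\nabla\psi|)}{|\nabla\psi|}\,h_\psi,
\]
with $\mathcal L_\zeta\psi:=0$ where $\nabla\psi=0$. Both coefficients are bounded and nonnegative, and they vanish when $|\nabla\psi|$ is small.

\begin{lemma}[Gauss--Green inequality]\label{lem:GG}
Let $\psi\colon M\to\R$ be locally semiconvex and let $\Omega$ be a bounded open set with smooth boundary. Then
\[
\int_\Omega\mathcal L_\zeta\psi\le\Per(\Omega)\int_0^\infty\zeta(t)\dd t .
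\]
\end{lemma}

\begin{proof}
For smooth $\psi$, \eqref{eq:qh} gives $\mathcal L_\zeta\psi=\Div(m(|\nabla\psi|)N_\psi)$, and the claim follows from the divergence theorem.

In general, mollify $\psi$ in finitely many charts covering $\overline\Omega$ and patch the results with a partition of unity. Since $\psi$ is locally Lipschitz and locally semiconvex, we obtain smooth functions $\psi_j$ with $\Hess\psi_j\ge-Cg$ on $\overline\Omega$, where $C$ is independent of $j$. Their gradients and Hessians converge almost everywhere to those of $\psi$, because the mollifications of a Radon measure converge almost everywhere to the density of its absolutely continuous part. Hence the functions $\mathcal L_\zeta\psi_j$ are uniformly bounded below and converge almost everywhere to $\mathcal L_\zeta\psi$. Fatou's lemma concludes the proof.
\end{proof}

\subsection{The isoperimetric inequality}
In the next statement, the inequality is due to Brendle \cite{Bre}. Its extension to sets of finite perimeter, with the equality case, is contained in \cite{APPS}. Equality is characterized there by metric cones and balls centered at a tip, and a smooth manifold which is a metric cone is Euclidean.

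\begin{theorem}[\cite{Bre,APPS}]\label{thm:iso}
Every nonempty bounded Lipschitz open set $\Omega\subset M$ satisfies $D(\Omega)\ge0$. If $D(\Omega)=0$, then $M$ is isometric to $\R^n$ and $\Omega$ is a ball.
\end{theorem}

\subsection{The radial model}
For radial functions on $\R^n$, equation \eqref{eq:phi} with eigenvalue $1-p$ becomes an equation for $Y=|\nabla\phi|^{p-1}$:
\begin{equation}\label{eq:Y}
Y'+\frac{n-1}{r}\,Y=(p-1)\big(1-|Y|^{p'}\big),\qquad Y(0)=0 .
\end{equation}

\begin{lemma}\label{lem:Y}
Problem \eqref{eq:Y} has a solution $Y\in C^1([0,\infty))\cap C^\infty((0,\infty))$ with $Y'>0$ and $\lim_{r\to\infty}Y(r)=1$. The function $\kappa(r):=rY'(r)/Y(r)$ satisfies
\begin{equation}\label{eq:kappa}
0<\kappa\le1,\qquad 1-\kappa(r)=O(r^{p'})\quad\text{as }r\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $a(Y)$ be the right-hand side of \eqref{eq:Y}. The contraction principle gives a local solution of
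\[
Y(r)=r^{1-n}\int_0^rs^{n-1}a(Y(s))\dd s,
\]
with $Y'(0)=(p-1)/n$. At a first zero of $Y'$ we would have $Y''=(n-1)Y/r^2>0$, which is impossible. So $Y'>0$ on the maximal interval of existence. Then \eqref{eq:Y} gives $a(Y)>0$, so $Y<1$ and the solution is global. Its limit $Y_\infty$ satisfies $a(Y_\infty)=\lim Y'=0$.

Since $a\circ Y$ decreases, the integral equation gives $r\,a(Y)\le nY\le(p-1)r$. As $1-\kappa=n-r\,a(Y)/Y$, we obtain $0\le1-\kappa\le nY^{p'}$.
\end{proof}

We put $\kappa(0):=1$ and
\begin{equation}\label{eq:E}
\tau:=Y^{1/(p-1)},\qquad E(r):=\exp\Big((n-1)\int_0^r\frac{1-\kappa(s)}{s\,\kappa(s)}\dd s\Big).
\end{equation}
Then $\tau\colon(0,\infty)\to(0,1)$ is an increasing diffeomorphism. By \eqref{eq:kappa}, $E$ is finite and nondecreasing, with $E(0)=1$.

\begin{lemma}[Eigenvalue of a ball]\label{lem:ball}
For $r>0$, let $z(r)>0$ be the solution of $z^{p-1}Y(z)=\beta r^{p-1}$. Then $z$ is increasing, and
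\begin{equation}\label{eq:ball}
\lambda_\beta(B_r)=-(p-1)\Big(\frac{z(r)}{r}\Big)^p,\qquad r\frac{\mathrm d}{\mathrm dr}\log|\lambda_\beta(B_r)|\le-\kappa(z(r)).
\end{equation}
\end{lemma}

\begin{proof}
Let $k:=z(r)/r$ and $Z(x):=k^{p-1}Y(k|x|)x/|x|$. Then $\Div Z=(p-1)(k^p-|Z|^{p'})$, and $\la Z,\nu\ra=\beta$ on $\partial B_r$. By Young's inequality,
\[
\beta\int_{\partial B_r}|u|^p=\int_{B_r}\Div(|u|^pZ)\le\int_{B_r}\big(|\nabla u|^p+(p-1)k^p|u|^p\big),
\]
with equality for $u(x)=\exp\int_0^{k|x|}\tau$. This proves the first formula. Differentiating the equation for $z$ gives $rz'/z=(p-1)/(p-1+\kappa(z))$. Hence the logarithmic derivative in \eqref{eq:ball} equals $-p\kappa(z)/(p-1+\kappa(z))$, which is at most $-\kappa(z)$.
\end{proof}

\section{The contact set and its transport rays}\label{sec:contact}

In this section and the next one, we assume that
\begin{equation}\label{eq:setting}
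\Omega\subset M\text{ is bounded, open, connected and smooth},\qquad\lambda_\beta(\Omega)=1-p,\qquad Y(L)\le\beta,
\end{equation}
where $L>0$ is a fixed number. Let $\phi$ be as in \eqref{eq:phi}. On the open set
\[
U:=\{x\in\Omega:\ 0<|\nabla\phi(x)|<\tau(L)\}
\]
the function $\phi$ is smooth. We abbreviate $N=N_\phi$, $q=q_\phi$, $h=h_\phi$, and we define on $U$
\begin{equation}\label{eq:rho}
\varrho:=\tau^{-1}(|\nabla\phi|)\in(0,L),\qquad
\xi:=\la\nabla\varrho,N\ra=\frac{q}{\tau'(\varrho)},\qquad
H:=\Div N=\frac{h}{\tau(\varrho)} .
\end{equation}
For the radial solution, $\varrho=|x|$, $\xi=1$ and $H=(n-1)/\varrho$.

Since $|\nabla\phi|^{p-2}\nabla\phi=Y(\varrho)N$, equations \eqref{eq:phi} and \eqref{eq:Y} give
\[
Y'(\varrho)\,\xi+Y(\varrho)H=Y'(\varrho)+\frac{n-1}{\varrho}Y(\varrho).
\]
Equivalently,
\begin{equation}\label{eq:linear}
\kappa(\varrho)\,\xi+\varrho H=\kappa(\varrho)+n-1\qquad\text{on }U .
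\end{equation}

\begin{definition}[Contact set]
For $s>0$, let $T_s(x):=\exp_x(s\nabla\phi(x))$. We denote by $\Gamma_s$ the set of those $x\in U$ for which
\begin{equation}\label{eq:contact}
\phi(w)+\frac{\sfd^2(w,T_s(x))}{2s}\ge\phi(x)+\frac s2|\nabla\phi(x)|^2\qquad\text{for every }w\in\overline\Omega .
\end{equation}
The \emph{contact set} is $\Gamma:=\bigcap_{s>0}\Gamma_s$.
\end{definition}

These sets are relatively closed in $U$. Taking $w=x$ shows that $\sfd(x,T_s(x))=s|\nabla\phi(x)|$ on $\Gamma_s$, so each point of $\Gamma$ is the origin of a ray. For $s'<s$, the triangle and Cauchy--Schwarz inequalities give
\[
\frac{\sfd^2(w,T_s(x))}{s}\le\frac{\sfd^2(w,T_{s'}(x))}{s'}+(s-s')|\nabla\phi(x)|^2 .
\]
Therefore $\Gamma_s\subset\Gamma_{s'}$.

\begin{lemma}[Jacobian estimate]\label{lem:jac}
On $\Gamma_s$ we have $1+sq\ge0$, $1+\frac{sh}{n-1}\ge0$ and
\[
|\det DT_s|\le(1+sq)\Big(1+\frac{sh}{n-1}\Big)^{n-1}.
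\]
In particular, $\xi\ge0$ and $H\ge0$ on $\Gamma$.
\end{lemma}

\begin{proof}
Fix $x\in\Gamma_s$ and let $\gamma(t):=T_t(x)$ for $t\in[0,s]$. Choose a parallel orthonormal frame along $\gamma$ whose first vector is $\gamma'/|\gamma'|$. In this frame, $J(t):=DT_t(x)$ solves
\[
J''+\mathcal RJ=0,\qquad J(0)=I,\qquad J'(0)=\Hess\phi(x),
\]
where $\mathcal R$ is symmetric, $\mathcal R_{11}=0$ and $\operatorname{tr}\mathcal R=\Ric(\gamma',\gamma')\ge0$.

We claim that $J(t)$ is invertible for $t<s$. By \eqref{eq:contact}, $\gamma$ minimizes $\phi(\gamma(0))+\frac12\int_0^s|\gamma'|^2$ among curves from $\Omega$ to $T_s(x)$. Hence the form
\[
\Hess\phi(V(0),V(0))+\int_0^s\big(|V'|^2-\la\mathcal RV,V\ra\big)\dd t
\]
is nonnegative on piecewise smooth fields with $V(s)=0$. Suppose that $J(t_0)b=0$ with $t_0<s$ and $b\ne0$. The field equal to $Jb$ on $[0,t_0]$ and to $0$ on $[t_0,s]$ makes the form vanish. It is then a minimizer, so it is $C^1$. This forces $J'(t_0)b=0$, hence $b=0$, a contradiction.

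On $[0,s)$, the matrix $Q:=J'J^{-1}$ is symmetric and satisfies $Q'+Q^2+\mathcal R=0$. Set
\[
u_1:=Q_{11},\qquad u_2:=\frac1{n-1}\sum_{i\ge2}Q_{ii}.
\]
Since $(Q^2)_{ii}\ge Q_{ii}^2$, we have $u_i'+u_i^2\le0$ for $i=1,2$. So the positive functions $j_i(t):=\exp\int_0^tu_i$ are concave, and
\[
0<j_1(t)\le1+tq,\qquad0<j_2(t)\le1+\frac{th}{n-1}.
\]
As $\det J=j_1j_2^{n-1}$, the estimates follow by letting $t\to s$. Letting $s\to\infty$ gives $q,h\ge0$ on $\Gamma$.
\end{proof}

\begin{proposition}[Lower bound for the slices]\label{prop:transport}
For every $0\le f\in C_c((0,L))$,
\begin{equation}\label{eq:transport}
\sigma\int_0^Lf(r)\,r^{n-1}\dd r\le\int_\Gamma f(\varrho)\,\big[\kappa(\varrho)+(1-\kappa(\varrho))\,\xi\big].
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: covering.} Let $0\le\zeta\in C_c((0,\tau(L)))$, extended by zero to $\R$. Fix $o\in\Omega$ and put
\[
\zeta_s(t):=\min\{\zeta(t'):\ |t'-t|\le\operatorname{diam}(\Omega)/s\}.
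\]
Let $y\in M$ satisfy $\zeta_s(\sfd(o,y)/s)>0$. Then $0<\sfd(w,y)/s<\tau(L)$ for every $w\in\overline\Omega$. Let $x$ minimize $\phi+\sfd^2(\cdot,y)/(2s)$ over $\overline\Omega$.

Suppose that $x\in\partial\Omega$. By the boundary condition in \eqref{eq:phi}, the vector $-\nabla\phi(x)$ points strictly into $\Omega$, and $|\nabla\phi(x)|\ge\beta^{1/(p-1)}\ge\tau(L)$. Moving in this direction with unit speed, $\phi$ decreases at rate at least $\tau(L)$. The term $\sfd^2(\cdot,y)/(2s)$ increases at rate at most $\sfd(x,y)/s<\tau(L)$. This contradicts minimality, so $x\in\Omega$.

By the first variation formula, a minimizing geodesic $\gamma\colon[0,s]\to M$ from $x$ to $y$ has $\gamma'(0)=\nabla\phi(x)$. Thus $y=T_s(x)$ and $|\nabla\phi(x)|=\sfd(x,y)/s$. It follows that $x\in\Gamma_s$ and $\zeta(|\nabla\phi(x)|)\ge\zeta_s(\sfd(o,y)/s)$. The area formula and Lemma \ref{lem:jac} now give
\[
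\frac1{s^n}\int_M\zeta_s\Big(\frac{\sfd(o,\cdot)}s\Big)\le\int_{\Gamma_s}\zeta(|\nabla\phi|)\Big(\frac1s+q\Big)\Big(\frac1s+\frac h{n-1}\Big)^{n-1}.
\]

\emph{Step 2: the limit $s\to\infty$.} We have $\zeta_s\to\zeta$ uniformly, and $s^{-n}|\{\sfd(o,\cdot)<st\}|\to\theta\omega_nt^n$ for every $t>0$. Hence the left-hand side tends to $\sigma\int\zeta(t)t^{n-1}\dd t$. On $\Gamma_1\cap\{|\nabla\phi|\in\operatorname{supp}\zeta\}$, the functions $q$ and $h$ are bounded below by Lemma \ref{lem:jac}, and therefore bounded above by \eqref{eq:linear}. Dominated convergence yields
\[
\sigma\int_0^{\tau(L)}\zeta(t)\,t^{n-1}\dd t\le\int_\Gamma\zeta(|\nabla\phi|)\,q\Big(\frac h{n-1}\Big)^{n-1}.
\]
Choose $\zeta$ so that $\zeta(\tau(r))\,\tau(r)^{n-1}\tau'(r)=f(r)\,r^{n-1}$. By \eqref{eq:rho}, we obtain
\begin{equation}\label{eq:nonlinear}
\sigma\int_0^Lf(r)\,r^{n-1}\dd r\le\int_\Gamma f(\varrho)\,\xi\Big(\frac{\varrho H}{n-1}\Big)^{n-1}.
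\end{equation}

\emph{Step 3: linearization.} Consider a point of $\Gamma$ where $\xi>0$, and write $\kappa=\kappa(\varrho)\in(0,1]$. By \eqref{eq:linear} and $H\ge0$,
\[
\Big(\frac{\varrho H}{n-1}\Big)^{n-1}=\Big(1-\frac{\kappa(\xi-1)}{n-1}\Big)^{n-1}\le e^{-\kappa(\xi-1)}\le\xi^{-\kappa}.
\]
The weighted arithmetic-geometric mean inequality then gives
\[
\xi\Big(\frac{\varrho H}{n-1}\Big)^{n-1}\le\xi^{1-\kappa}\le\kappa+(1-\kappa)\xi .
\]
The inequality between the outer terms also holds where $\xi=0$. Inserting it in \eqref{eq:nonlinear} proves \eqref{eq:transport}.
\end{proof}

\section{A mean value lemma on the contact set}\label{sec:mean}

We push three measures on $\Gamma$ forward to the interval $(0,L)$:
\[
\mu:=\varrho_\#(\vol|_\Gamma),\qquad\mu_\xi:=\varrho_\#(\xi\vol|_\Gamma),\qquad\mu_H:=\varrho_\#(H\vol|_\Gamma).
\]
They are nonnegative by Lemma \ref{lem:jac} and locally finite by \eqref{eq:linear}. The analogue of the right-hand side of \eqref{eq:CR} is
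\begin{equation}\label{eq:F}
F(r):=\Per(\Omega)-\int_{\Gamma\cap\{\varrho>r\}}H,\qquad r\in(0,L).
\end{equation}

\begin{proposition}[Mean value lemma]\label{prop:mean}
The function $F$ is nondecreasing and right-continuous, with $0\le F\le\Per(\Omega)$ and $F(L^-)=\Per(\Omega)$. As measures on $(0,L)$,
\begin{equation}\label{eq:mean}
F'=\mu_H,\qquad\mu_\xi\le F\dd r .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the envelope.} Fix $s>0$ and consider the compact set $K:=\{y\in M:\sfd(y,\overline\Omega)\le s\}$. Define
\[
\phi^*(y):=\min_{w\in\overline\Omega}\Big(\phi(w)+\frac{\sfd^2(w,y)}{2s}\Big),\qquad
\psi(w):=\max_{y\in K}\Big(\phi^*(y)-\frac{\sfd^2(w,y)}{2s}\Big).
\]
The function $\psi$ is locally semiconvex on $M$, and $\psi\le\phi$ on $\overline\Omega$. If $x\in\Gamma$, then $T_s(x)\in K$, because $|\nabla\phi(x)|<1$. Moreover, \eqref{eq:contact} gives $\phi^*(T_s(x))=\phi(x)+\frac s2|\nabla\phi(x)|^2$. Hence $\psi=\phi$ on $\Gamma$. At every density point of $\Gamma$ where $\psi$ has a second-order expansion, this expansion agrees with that of $\phi$. Thus
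\begin{equation}\label{eq:jets}
\nabla\psi=\nabla\phi,\qquad\Hess\psi=\Hess\phi\qquad\text{a.e.\ on }\Gamma .
\end{equation}

\emph{Step 2: a lower bound valid outside $\Gamma$ as well.} We claim that
\begin{equation}\label{eq:lower}
q_\psi\ge-\frac1s,\qquad h_\psi\ge-\frac{n-1}s\qquad\text{a.e.\ on }\{\nabla\psi\ne0\}.
\end{equation}
Let $\psi$ have a second-order expansion at $w$, with $\nabla\psi(w)\ne0$, and let $y$ attain the maximum defining $\psi(w)$. Then $\ell:=\sfd(w,y)>0$, since otherwise $\psi$ would be touched from below at $w$ by a smooth function with zero gradient.

For $0<\epsilon<\ell$, let $y_\epsilon$ be the point at distance $\epsilon$ from $y$ on a minimizing geodesic from $y$ to $w$. The function $d_\epsilon:=\sfd(\cdot,y_\epsilon)$ is smooth near $w$, and $\phi^*(y)-(\epsilon+d_\epsilon)^2/(2s)$ touches $\psi$ from below at $w$. Therefore, at $w$,
\[
N_\psi=-\nabla d_\epsilon,\qquad
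\Hess\psi\ge-\frac1s\big(\nabla d_\epsilon\otimes\nabla d_\epsilon+\ell\,\Hess d_\epsilon\big).
\]
We have $\Hess d_\epsilon(\nabla d_\epsilon,\cdot)=0$, and the Laplacian comparison theorem gives $\Delta d_\epsilon(w)\le(n-1)/(\ell-\epsilon)$. Letting $\epsilon\to0$ proves \eqref{eq:lower}.

\emph{Step 3: integration.} Let $0\le\zeta\in C_c((0,\tau(L)))$. By \eqref{eq:lower}, $\mathcal L_\zeta\psi\ge-C/s$ almost everywhere, where $C$ depends only on $\zeta$ and $n$. Using \eqref{eq:jets} and Lemma \ref{lem:GG},
\[
\int_\Gamma\mathcal L_\zeta\phi\le\int_\Omega\mathcal L_\zeta\psi+\frac{C|\Omega|}s\le\Per(\Omega)\int_0^\infty\zeta(t)\dd t+\frac{C|\Omega|}s .
\]
Let $s\to\infty$. Given $0\le f\in C_c((0,L))$, choose $\zeta$ with $\zeta(\tau(r))\tau'(r)=f(r)$. By \eqref{eq:rho}, the inequality becomes
\[
\int_\Gamma f(\varrho)\,\xi+\int_\Gamma H\int_0^\varrho f(r)\dd r\le\Per(\Omega)\int_0^Lf(r)\dd r .
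\]
By Tonelli's theorem, this says that $\int f\dd\mu_\xi\le\int fF\dd r$. In particular $F\ge0$ almost everywhere, hence everywhere by monotonicity. So $\mu_H$ is finite, and the remaining assertions follow from $F(r)=\Per(\Omega)-\mu_H((r,L))$.
\end{proof}

\section{The reverse Faber--Krahn inequality}\label{sec:proof}

We first solve the one-dimensional problem. Recall the function $E$ from \eqref{eq:E}.

\begin{lemma}[Duhamel's principle]\label{lem:duhamel}
Let $W$ be a right-continuous function of bounded variation on $(0,L)$. Suppose that
\begin{equation}\label{eq:ode}
\varsigma:=W'+\frac1r\Big(1+(n-1)\frac{1-\kappa}{\kappa}\Big)W\dd r
\end{equation}
is a nonnegative measure. Then $rE(r)W(r)=\int_{(0,r]}tE(t)\dd\varsigma(t)$. In particular,
\begin{equation}\label{eq:duhamel}
0\le rE(r)W(r)\le LE(L)W(L^-)\qquad\text{for every }r\in(0,L).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:E}, we have $(rEW)'=rE\varsigma$ in the sense of distributions. Since $W$ is bounded and $E(0)=1$, the product $rEW$ tends to $0$ as $r\to0$.
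\end{proof}

\begin{proposition}[Perimeter and volume bounds]\label{prop:key}
Assume \eqref{eq:setting}. Then
\begin{align}
\Per(\Omega)&\ge\sigma L^{n-1},\label{eq:per}\\
|\Omega|&\ge\theta\omega_nL^n-\frac{L\,(E(L)-1)}{n-1}\big(\Per(\Omega)-\sigma L^{n-1}\big).\label{eq:vol}
\end{align}
\end{proposition}

\begin{proof}
As relations between measures on $(0,L)$, Proposition \ref{prop:transport} and \eqref{eq:linear} read
\begin{equation}\label{eq:system}
\sigma r^{n-1}\dd r\le\kappa\,\mu+(1-\kappa)\,\mu_\xi,\qquad(n-1+\kappa)\,\mu=\kappa\,\mu_\xi+r\,\mu_H .
\end{equation}
Multiply the first relation by $n-1+\kappa$ and eliminate $\mu$ with the second. The coefficient of $\mu_\xi$ is then
\[
\kappa^2+(1-\kappa)(n-1+\kappa)=\kappa+(n-1)(1-\kappa)>0 .
\]
Hence \eqref{eq:mean} gives
\[
(n-1+\kappa)\,\sigma r^{n-1}\dd r\le\kappa\,rF'+\big(\kappa+(n-1)(1-\kappa)\big)F\dd r .
\]
If $F$ is replaced with $\sigma r^{n-1}$, this is an equality. Thus $W:=F-\sigma r^{n-1}$ satisfies the hypothesis of Lemma \ref{lem:duhamel}. Since $W(L^-)=\Per(\Omega)-\sigma L^{n-1}$, we obtain \eqref{eq:per}.

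The first relation in \eqref{eq:system} and the bound $\mu_\xi\le F\dd r$ also give
\[
\mu\ge\Big(\sigma r^{n-1}-\frac{1-\kappa}{\kappa}W\Big)\dd r=\Big(\sigma r^{n-1}-\frac{E'}{(n-1)E^2}\,rEW\Big)\dd r .
\]
We integrate over $(0,L)$ and use \eqref{eq:duhamel}:
\[
|\Omega|\ge\mu((0,L))\ge\theta\omega_nL^n-\frac{LE(L)W(L^-)}{n-1}\Big(1-\frac1{E(L)}\Big).
\]
This is \eqref{eq:vol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
With $z$ as in Lemma \ref{lem:ball}, set
\begin{equation}\label{eq:c}
\kappa_*:=\min_{[0,z(R)]}\kappa,\qquad c:=\frac{\kappa_*}{n\,E(z(R))}.
\end{equation}
For fixed $n$ and $p$, this is a positive continuous function of $\beta R^{p-1}$.

\emph{Step 1: smooth sets.} Suppose that $\partial\Omega$ is smooth, and write $\lambda_\beta(\Omega)=-(p-1)k^p$ with $k>0$. The eigenvalue of $\Omega$ is the least of the eigenvalues of its finitely many components. Choose a component attaining it. In the metric $k^2g$, with parameter $k^{1-p}\beta$, this component satisfies \eqref{eq:setting} for every $L$ with $Y(L)\le k^{1-p}\beta$. Inequalities \eqref{eq:per} and \eqref{eq:vol} remain true when volume and perimeter are increased, so they hold for $\Omega$ itself. In the metric $k^2g$, the set $\Omega$ has perimeter $\sigma(kR)^{n-1}$ and volume $(1-D(\Omega))\,\theta\omega_n(kR)^n$.

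By \eqref{eq:per}, every admissible $L$ satisfies $L\le kR$. Since $Y<1$, this forces $k^{1-p}\beta<1$. We may therefore take
\[
L:=Y^{-1}(k^{1-p}\beta),\qquad\eta:=\frac L{kR}\in(0,1].
\]
Then $L^{p-1}Y(L)=\beta(\eta R)^{p-1}$. Hence $L=z(\eta R)\le z(R)$, and Lemma \ref{lem:ball} gives
\begin{equation}\label{eq:eta}
\frac{\lambda_\beta(\Omega)}{\lambda_\beta(B_R)}=\frac{\lambda_\beta(B_{\eta R})}{\lambda_\beta(B_R)}\ge\eta^{-\kappa_*}\ge1+\kappa_*(1-\eta).
\end{equation}
On the other hand, dividing \eqref{eq:vol} by $\theta\omega_n(kR)^n$ gives
\[
D(\Omega)\le1-\eta^n+\frac n{n-1}\,\eta\,\big(E(L)-1\big)(1-\eta^{n-1})\le n\,E(z(R))\,(1-\eta).
\]
Together with \eqref{eq:eta} and $\lambda_\beta(B_R)<0$, this proves the first inequality in \eqref{eq:main}.

\emph{Step 2: Lipschitz sets.} Apply Step 1 to the sets $\Omega_j$ of Lemma \ref{lem:approx}. Their radii, deficits and constants \eqref{eq:c} converge to those of $\Omega$, and $\lambda_\beta(\Omega)\le\liminf_j\lambda_\beta(\Omega_j)$. So the first inequality in \eqref{eq:main} holds for $\Omega$. The second follows from $D(\Omega)\ge0$.

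\emph{Step 3: equality.} If $\lambda_\beta(\Omega)=\lambda_\beta(B_R)$, then $D(\Omega)=0$ by \eqref{eq:main}, and Theorem \ref{thm:iso} applies. The converse is immediate.
\end{proof}

We record two consequences in Euclidean space. Let $\mathcal A(\Omega)$ be the Fraenkel asymmetry, that is, the minimum of $|\Omega\triangle B'|/|\Omega|$ over balls $B'$ with $|B'|=|\Omega|$. Let
\[
S(\Omega):=\min\Big\{\int_\Omega\big(|\nabla u|^p+|u|^p\big):\ u\in W^{1,p}(\Omega),\ \int_{\partial\Omega}|u|^p=1\Big\}
\]
be the best constant in the Sobolev trace inequality.

\begin{corollary}
Let $\Omega\subset\R^n$ be a nonempty bounded Lipschitz open set with $\Per(\Omega)=\Per(B_R)$. Then:
\begin{enumerate}
\item $\lambda_\beta(B_R)-\lambda_\beta(\Omega)\ge c'\mathcal A(\Omega)^2$, with $c'=c'(n,p,\beta,R)>0$;
\item $S(\Omega)\le S(B_R)$, with equality only if $\Omega$ is a ball.
\end{enumerate}
\end{corollary}

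\begin{proof}
The quantitative isoperimetric inequality \cite{FMP} states that
\[
(1-D(\Omega))^{-(n-1)/n}\ge1+c_n\mathcal A(\Omega)^2
\]
for some $c_n>0$. Since $\mathcal A\le2$, it follows that $D(\Omega)\ge c_n\mathcal A(\Omega)^2/(1+4c_n)$, and \eqref{eq:main} gives (1).

For (2), take $\beta=S(\Omega)$, so that $\lambda_\beta(\Omega)=-1$. Then $\lambda_\beta(B_R)\ge-1$, which means that $S(B_R)\ge\beta$. If $S(B_R)=\beta$, then $\lambda_\beta(B_R)=-1$, and the equality case of Theorem \ref{thm:main} applies.
\end{proof}

\appendix
\section{On the approximation of Lipschitz sets}\label{app}

The following smoothing construction is standard. We include it to check the behavior of the eigenvalue.

\begin{lemma}\label{lem:approx}
Let $\Omega\subset M$ be a nonempty bounded Lipschitz open set. There are bounded open sets $\Omega_j$ with smooth boundary such that
\[
|\Omega_j|\to|\Omega|,\qquad\Per(\Omega_j)\to\Per(\Omega),\qquad\liminf_j\lambda_\beta(\Omega_j)\ge\lambda_\beta(\Omega).
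\]
\end{lemma}

\begin{proof}
Let $b$ be the signed distance from $\partial\Omega$, negative in $\Omega$. In a chart where $\Omega$ is a Lipschitz subgraph, the interior and exterior cone conditions give $\partial_{x_n}b\ge c_0>0$ almost everywhere near $\partial\Omega$. A partition of unity yields a smooth vector field $V$ with $Vb\ge c_0$ almost everywhere in a neighborhood of $\partial\Omega$. Mollifying, we find a smooth function $\tilde b$, as uniformly close to $b$ as we wish, with $V\tilde b\ge c_0/2$ in a fixed smaller neighborhood.

Then $\Sigma:=\{\tilde b=0\}$ is a smooth closed hypersurface. For small $\epsilon>0$ and $\tilde b$ close enough to $b$, the flow of $V$ identifies a neighborhood of $\partial\Omega$ with $\Sigma\times(-2\epsilon,2\epsilon)$. In these coordinates $\Omega=\{(y,t):t<f(y)\}$, where $f$ is Lipschitz and $|f|<\epsilon$.

Choose smooth, uniformly Lipschitz functions $f_j$ with $f_j\to f$ uniformly and $\nabla f_j\to\nabla f$ almost everywhere. Let $\chi\in C_c^\infty((-2\epsilon,2\epsilon))$ equal $1$ on $[-\epsilon,\epsilon]$, and define
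\[
\Psi_j(y,t):=\big(y,\ t+\chi(t)(f_j-f)(y)\big),
\]
extended by the identity. For large $j$, these maps are uniformly bi-Lipschitz and $\Omega_j:=\Psi_j(\Omega)$ is smooth. The metrics $g_j:=\Psi_j^*g$ are uniformly equivalent to $g$ and converge to it almost everywhere. The Jacobians $a_j$ of $\Psi_j$ on $\Omega$, and $a_j^\partial$ on $\partial\Omega$, are bounded above and below by positive constants and tend to $1$ almost everywhere. This gives the convergence of volumes and perimeters.

Let $u_j$ be a normalized minimizer on $\Omega_j$ and let $w_j:=u_j\circ\Psi_j$. Then
\[
\int_\Omega a_j|w_j|^p=1,\qquad
\int_\Omega|A_j\nabla w_j|^p-\beta\int_{\partial\Omega}a_j^\partial|w_j|^p=\lambda_\beta(\Omega_j)<0,
\]
where $A_j:=a_j^{1/p}(g^{-1}g_j)^{-1/2}$ tends to the identity boundedly and almost everywhere. By \eqref{eq:trace}, the sequence $w_j$ is bounded in $W^{1,p}(\Omega)$. Along a subsequence realizing the lower limit, $w_j\to w$ weakly in $W^{1,p}(\Omega)$ and strongly in $L^p(\Omega)$ and $L^p(\partial\Omega)$. Moreover, $A_j\nabla w_j\to\nabla w$ weakly in $L^p$. Hence $\int_\Omega|w|^p=1$ and
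\[
\lambda_\beta(\Omega)\le\int_\Omega|\nabla w|^p-\beta\int_{\partial\Omega}|w|^p\le\liminf_j\lambda_\beta(\Omega_j).\qedhere
\]
\end{proof}

\end{document}
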